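# Superexponential growth of the vorticity gradient for smooth two-dimensional Euler flows without boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the unforced Euler equation on the flat cylinder $\mathbb R\times\mathbb T$, with $C^\infty$ compactly supported initial vorticity, such that $\|\nabla\omega(t)\|_\infty\ge e^{ct^2}$ and $\|\nabla u(t)\|_\infty\ge ct$ for all $t\ge0$. For smooth finite-energy flows without boundary, the previously known lower bounds on $\nabla\omega$ were subexponential.

## 1. Introduction

The vorticity of a two-dimensional ideal fluid satisfies
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_y,-\partial_x).$$
Smooth solutions are global, and $\|\nabla\omega\|_\infty$ grows at most double exponentially [12, 14]. Kiselev and Šverák [9] attained this rate in a disc; see also [13, 16]. These examples need vorticity that does not vanish on a solid boundary. Without a boundary, the best results are the following.

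- On the torus, Denisov [6] proved superlinear growth for smooth data, and expected the true rate to be exponential. Jeong, Yao and Zhou [8] obtained $\limsup\|\nabla\omega\|_\infty/(t\log t)=\infty$ on the torus, and also for compactly supported data in the plane, improving [4].
- Zlatoš [15] obtained exponential growth on the torus for $C^{1,\alpha}$ vorticity (see also [11]), and exponential growth of $\nabla^2\omega$ for smooth vorticity. Denisov [7] obtained double exponential growth on finite time intervals.
- Chen and Zhang [2] constructed smooth finite-energy solutions in the plane, with noncompact support, that exceed any prescribed rate $e^{o(t)}$ along a sequence of times. They also obtained double exponential growth for a solution with infinite energy and unbounded velocity.

To my knowledge, exponential growth of $\nabla\omega$ has not been proved for any smooth finite-energy flow without boundary. We prove faster growth.

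**Theorem.** *On $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ there are $\omega_0\in C_c^\infty$, with velocity in every Sobolev space $H^m$, and $c>0$ such that the smooth Euler solution satisfies*
$$\|\nabla\omega(t)\|_{L^\infty}\ge e^{ct^2},\qquad \|\nabla u(t)\|_{L^\infty}\ge ct\qquad\text{for all }t\ge0 .$$
*More precisely, there is $a>0$ such that $\omega(t)$ takes the values $0$ and $a$ at two points at distance at most $ae^{-ct^2}$.*

The theorem does not reach the double exponential rate. It also leaves open the torus and finite-energy flows in the plane, because we use the exponential decay of the Biot–Savart kernel along the cylinder.

**The mechanism.** A travelling vortex pair carries a bubble of fluid. We fill the two halves of the bubble with weak constant vorticities $\pm a$. The rear stagnation point is then a corner of Bahouri–Chemin type [1], with logarithmically infinite strain. For smooth data, a transition layer rounds off this corner.

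A second, slightly faster pair runs ahead, and its field erodes the bubble at rate $e^{-\gamma t}$. We show that the transition layer then always passes just *outside* the rear stagnation point, at distance roughly $e^{-\gamma t/2}$. So the corner is sharp over about $\gamma t$ dyadic scales, and the strain is of order $t$. The stagnation point itself receives only fluid of vorticity $\pm a$, and the layer between these two values is compressed at a rate of order $t$.

The bubble is solved forward in time and the vortex cores backward from $t=\infty$. The wake is only confined by a barrier.

Exhausting a layer at a saddle is Denisov's idea [6]. The rear stagnation point of a dipole was used in [2, 4, 8]. The expansion (3.1) is a version of the key lemma of [9]. Erosion as a source of gradients is known in physics as vortex stripping [10]; see also [3]. Separating vortex pairs were constructed from $t=\infty$ in [5].

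## 2. Setting

### 2.1 The strip

We take $\omega$ odd in $y$ and work in $S=\mathbb R\times(0,\pi)$, with $z=(x,y)$. A vorticity in $C_c^\infty(S)$ extends to a smooth one on the cylinder. We call $\{y=0\}$ the axis. The velocity is $\nabla^\perp G\omega$, where
$$G(z,z')=\frac1{4\pi}\log\frac{\cosh(x-x')-\cos(y+y')}{\cosh(x-x')-\cos(y-y')}=\sum_{k\ge1}\frac{e^{-k|x-x'|}}{\pi k}\sin ky\,\sin ky'. \tag{2.1}$$
With $\bar z'=(x',-y')$ and $\mathsf e=e^{-|x-x'|/2}$, we have
$$0\le G\le C\mathsf e\log\Big(1+\frac{yy'}{|z-z'|^2}\Big),\quad |\nabla_{z'}G|\le\frac{C\mathsf e\,y}{|z-z'||z-\bar z'|},\quad |\partial_xG|\le\frac{C\mathsf e\,yy'}{|z-z'||z-\bar z'|^2}. \tag{2.2}$$
Write $G=\mathcal N+G^\circ$, where $\mathcal N=-\frac1{2\pi}\log|z-z'|$.

**Lemma 2.1.** *Let $-\Delta\psi=f$, $|f|\le a$, in the upper half-disc of radius $r$ centred at $(x,0)$, with $\psi=0$ on the axis. Let $0<y\le r/2$. If $f$ is constant where $y'>M(y+|x'-x|^2/r)$, then*
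$$|\partial_x\psi(x,y)|\le y\big(Cr^{-1}\sup|\nabla\psi|+C_Ma\big).$$

*Proof.* Adding a multiple of $y'^2$ to $\psi$, we may assume that the constant is zero. Subtract the half-plane potential of $f$. The harmonic remainder is estimated by reflection. For the potential, the integral of $y'|z-z'|^{-1}|z-\bar z'|^{-2}$ over the support of $f$ is at most $C_M$. ∎

### 2.2 A point vortex

A unit point vortex at $z_0=(0,d)$, $0<d<\pi/2$, moves with speed $v_0(d)=\cot d/(4\pi)$. In its frame the stream function is $\Psi_0=G(\cdot,z_0)-v_0y$. Formula (2.1) gives the following.

- $\Psi_0$ is even in $x$, and $\partial_x\Psi_0<0$ for $x>0$.
- $\partial_y\Psi_0(x,0)=\frac{\sin d}{2\pi(\cosh x-\cos d)}-v_0$ has exactly two zeros $\pm b$, both simple.
- $\partial_y\Psi_0(0,y)$ is positive for $y<d$ and negative for $y>d$.

So the bubble $\{\Psi_0>0\}$ is bounded by the axis and by a smooth arc $\Lambda_0$ orthogonal to it. The fluid moves along $\Lambda_0$ from the front point $F=(b,0)$ to the rear point $R=(-b,0)$. Let $s\in\mathbb R$ be its time parameter.

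The area of the bubble is positive, and tends to $0$ as $d\to0$ by (2.2). We fix $d$ at which the derivative of the area is nonzero, that is,
$$\int_{\Lambda_0}\partial_d\Psi_0\,ds\ne0. \tag{2.3}$$

### 2.3 Coordinates along the arc

Using short transversal segments of length comparable to $y$, choose a neighbourhood $\mathcal T$ of $\Lambda_0$ with coordinates $(\sigma,\tau)\in\mathbb R\times[-2,2]$ such that
$$(\sigma,\tau)=\Big(\log y,\frac{b-x}y\Big)\ \text{near }F,\qquad(\sigma,\tau)=\Big(-\log y,\frac{\xi}y\Big)\ \text{near }R,\qquad \xi:=x+b .$$
We arrange that $\Lambda_0\subset\{|\tau|\le\frac14\}$ and $\partial_\tau\Psi_0\asymp y^2$. Note that $y\asymp e^{-|\sigma|}$. When $b$ is perturbed below, we perturb the coordinates so that these formulas persist.

Fix $x_1$ with $\mathcal T\subset\{|x|<x_1-2\}$. Fix a closed disc $B_0$ centred at $z_0$ such that $3B_0$ lies in the bubble and misses $\mathcal T$.

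In $\mathcal T$, Hölder norms, the distance $\mathsf d$ and the gradient $\partial$ refer to $(\sigma,\tau)$. The symbol $\nabla$ is always Euclidean. The form $\nabla^\perp f\cdot\nabla g\,dz$ has the same expression in both coordinate systems. Put $\mathcal T_\sigma=\mathcal T\cap\{|\sigma'-\sigma|\le1\}$. By (2.2) and harmonicity,
$$|\partial_{z'}G|\le \frac{Ce^{-|\sigma-\sigma'|}}{\min(1,\mathsf d)},\qquad|\partial_z\partial_{z'}G|\le \frac{Ce^{-|\sigma-\sigma'|}}{\min(1,\mathsf d)^2}. \tag{2.4}$$
Integration and Hölder's inequality give two consequences.

**(P1)** Suppose that a measure on $\mathcal T_{\sigma'}$ has total variation at most $M$ per unit length in $\sigma$, on every interval. Then its potential has $C^{1/2}(\mathcal T_\sigma)$ norm at most $CMe^{-|\sigma-\sigma'|}$. Moving its mass by at most $\kappa$ in $\tau$ changes the potential by at most $CM\kappa^{1/2}e^{-|\sigma-\sigma'|}$.

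**(P2)** If a vector field $\mathbf f$ is supported in a subset of $\mathcal T_{\sigma'}$ of coordinate area $\kappa$, then $\int\mathbf f\cdot\partial_{z'}G\,d\sigma' d\tau'$ has $C^{1/2}(\mathcal T_\sigma)$ norm at most $C\|\mathbf f\|_\infty\kappa^{1/4}e^{-|\sigma-\sigma'|}$.

### 2.4 Order of the parameters

Put $\beta=1/10$. After $d$, we choose a small radius $r_0$, a large exponent $p$, small numbers $\alpha\le1/4$ and $\delta$, and a large number $A$. We then choose small $\gamma$, $\varepsilon$, $a$ and large $N$, $t_0$, in this order. The only exception is that $\gamma$ is adjusted by a factor in $[\frac12,1]$ after $\varepsilon$ is fixed.

Constants $c,C$ are independent of $A$ and of all later parameters. Constants $C_A$ may also depend on $A$. Constants $C'$ may depend on everything except $t_0$. The solution is built for $t\ge t_0$.

## 3. A travelling vortex with two corners

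Fix a smooth radial $\bar\omega\ge0$ of integral one, supported in the unit disc and equal to a positive constant near $0$. The function $\bar\psi=\mathcal N\bar\omega-\mathcal N\bar\omega(0)$ is strictly decreasing in the radius, so $\bar\omega=f(\bar\psi)$ with $f\in C^\infty(\mathbb R)$. We use the following standard nondegeneracy.

**(ND)** *If $w=f'(\bar\psi)\mathcal Nw$ has angular frequency $k\ge1$, then $w=0$ when $k\ge2$, and $w$ is a directional derivative of $\bar\omega$ when $k=1$.*

Indeed, the radial factor $n$ of $\mathcal Nw$ solves $-n''-n'/r+k^2n/r^2=f'(\bar\psi)n$. The function $n_1=-\bar\psi'>0$ solves this equation with $k=1$. Integration by parts gives $\int rn_1^2((n/n_1)')^2+(k^2-1)\int n^2/r=0$.

**Proposition 3.1.** *For small $\varepsilon>0$ and $a\ge0$ there are a speed $v$, a core $\omega_c\in C_c^\infty(B(z_0,2\varepsilon))$, and a function*
$$\Psi^*=G\omega_c+aG\theta^*-vy,\qquad\theta^*=1_{\{\Psi^*>0\}},$$
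*even in $x$, such that $U=\nabla^\perp\Psi^*$ satisfies $U\cdot\nabla\omega_c=0$. Moreover:*

*(a) As $\varepsilon,a\to0$, the rescaled core tends to $\bar\omega$, and $\nabla\Psi^*\to\nabla\Psi_0$ uniformly away from $z_0$. As $a\to0$ with $\varepsilon$ fixed, $\Psi^*$ tends to its value at $a=0$ in $C^1$, and smoothly near the core.*

*(b) There are stagnation points $F,R=(\pm b,0)$ near those of $\Psi_0$. For small $r$ there is $\Omega(r)\asymp1+a\log(1/r)$ such that*
$$|\nabla\Psi^*-\Omega(r)\nabla(\xi y)|\le C(a+r)r\qquad\text{when }|z-R|\le r. \tag{3.1}$$
*The mirror statement holds at $F$.*

*(c) The zero set $\Lambda$ of $\Psi^*$ in $S$ is a graph over $\sigma$ in $\{|\tau|\le\frac12\}$. With $L=1+a|\sigma|$, we have in $\mathcal T$*
$$\partial_\tau\Psi^*\asymp Ly^2,\qquad U\cdot\nabla\sigma\asymp L,\qquad\|\Psi^*\|_{C^{1,1/2}(\mathcal T_\sigma)}\le CLy^2. \tag{3.2}$$
*Outside $\mathcal T$, $|\Psi^*|\ge cy\min(1,|z-F|,|z-R|)$.*

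*Proof.* Let $0\le\vartheta\le1$ be even in $x$ and supported in $\{|x|\le x_1\}$. We seek $\omega_c=\varepsilon^{-2}f(\psi((z-z_0)/\varepsilon))$, with $\psi\in C^1(\bar B(0,3))$ even in $x$ and
$$\psi=\mathcal P\big[\mathcal Nf(\psi)+(G^\circ\omega_c+aG\vartheta)(z_0+\varepsilon\,\cdot)\big].$$
Here $\mathcal P$ subtracts the first-order Taylor polynomial at $0$.

The operator $I-\mathcal P\mathcal Nf'(\bar\psi)$ is the identity plus a compact operator. It is injective on frequencies $k\ge2$ by (ND). On frequencies $0$ and $1$, an element of the kernel is a regular solution of the radial equation with zero leading coefficient, so it vanishes. The remaining terms are $O(\varepsilon)$, as are their Lipschitz constants in $\psi$. The contraction principle therefore gives a unique $\psi$ near $\bar\psi$, depending continuously on $aG\vartheta\in C^1$.

By evenness, the subtracted polynomial has the form $\text{const}+vy$. So $\Psi=G\omega_c+aG\vartheta-vy$ equals the rescaled $\psi$ plus a constant near the core, and the core is steady. The resulting identity $\int\omega_c\nabla^\perp\Psi=0$ gives
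$$v\int\omega_c=\int\omega_c\,\partial_y(G^\circ\omega_c+aG\vartheta).$$
Thus $v\to v_0$, and $\nabla\Psi\to\nabla\Psi_0$ away from $z_0$, uniformly in $\vartheta$.

Apply Schauder's theorem to $\vartheta\mapsto1_{\{|x|\le x_1\}}\min(1,n\Psi_+)$ and let $n\to\infty$. A weak limit $\vartheta$ equals $1$ where $\Psi>0$ and $0$ where $\Psi<0$. On $\{\Psi=0\}$ we have $a\vartheta=-\Delta\Psi=0$ almost everywhere. This gives $\Psi^*$. It is positive on $B_0$ by the minimum principle. Elliptic regularity then gives the smoothness of the core and (a).

The intermediate value theorem gives $R$. In a fixed half-disc $B^+$ around $R$, write $\Psi^*$ as a harmonic function plus the half-plane potential of $a\theta^*1_{B^+}$. Expand the kernel for $|z'-R|>2r$, estimate the rest directly, and use $\nabla\Psi^*(R)=0$. This gives (3.1) with
$$\Omega(r)=\Omega_0+\frac{2a}\pi\int_{B^+\cap\{|z'-R|>r\}}\frac{\xi'y'}{|z'-R|^4}\,\theta^*\,dz',$$
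where $\Omega_0$ is close to the positive strain of $\Psi_0$ at its rear point.

Suppose that $r$ is small and $\Omega(r)\ge\Omega_0/2$. Then $\Psi^*/y=\Omega(r)\xi+O((a+r)r)$. So in the annulus $r/2<|z-R|<r$ we have $\theta^*=1_{\{\xi>0\}}$ outside $\{|\xi|\le r/100\}$. Hence $\Omega(r/2)-\Omega(r)\asymp a$, and induction proves (b).

Part (c) follows from (3.1) near the corners, from (a) elsewhere, and from interior elliptic estimates. ∎

Parametrize $\Lambda$ by the time $s$ of the flow $U$, with $s=0$ at $\sigma=0$. Then $d\sigma/ds\asymp L$. We extend functions of $s$ to $\mathcal T$ as functions of $\sigma$.

## 4. Solving for a core backward in time

Let $K=\bar B(z_0,2\varepsilon)$. The support of $\nabla\omega_c$ lies in an annulus filled with closed orbits of $U$. In action–angle variables, the $k$-th derivatives of the flow $\Phi_{t'}$ of $U$ are $O((1+|t'|)^k)$ there. For exponentially decaying $\phi\in C([t_0,\infty);C^2(K))$, put
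$$w^{\rm lin}[\phi](t)=\int_0^\infty\big(\nabla^\perp\phi(t+t')\cdot\nabla\omega_c\big)\circ\Phi_{t'}\,dt',\qquad\mathcal C\phi=Gw^{\rm lin}[\phi]\big|_K .$$

**Lemma 4.1.** *Let $\|\phi(t)\|_{C^2}\le C'e^{-\gamma't}$ with $\gamma'>0$, and let $t_0$ be large. There is $w[\phi]$, supported inside $K$, such that $\omega_c+w[\phi]$ is transported by $U+\nabla^\perp\phi$ and*
$$\|w[\phi]\|_{C^1}\le C'e^{-\gamma't},\qquad\|w[\phi]-w^{\rm lin}[\phi]\|_{C^{1/4}}\le C'e^{-7\gamma't/4}.$$
*If $\phi$ decays exponentially in $C^{k+1,1/2}$, $k\ge1$, then $w[\phi]$ decays exponentially in $C^{k,1/2}$.*

*Proof.* Cut $\phi$ off outside an annular neighbourhood of $\operatorname{supp}\nabla\omega_c$. Let $X_{t'}$ be the flow of $U+\nabla^\perp\phi$ from time $t$ to time $t+t'$. Then $Y_{t'}=\Phi_{-t'}\circ X_{t'}$ is the flow of a field whose $C^1$ norm is at most $C'(1+t')^3e^{-\gamma'(t+t')}$. So $Y_{t'}$ converges to some $Y_\infty$, and $\|Y_{t'}-\mathrm{id}\|_{C^1}\le C'e^{-\gamma't}$.

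Define $\omega_c+w[\phi]=\omega_c\circ Y_\infty=\lim\omega_c\circ X_{t'}$. This function is transported, and its gradient is supported where the cutoff equals one. The function $w[\phi]$ is given by the integral defining $w^{\rm lin}$, with $\Phi_{t'}\circ Y_{t'}$ in place of $\Phi_{t'}$. So the difference is $O(e^{-2\gamma't})$ in $C^0$ and $O(e^{-\gamma't})$ in $C^1$, and we interpolate. The same flow estimate in $C^{k,1/2}$ gives the last assertion. ∎

Write $\mathcal C\phi(t)=\int_0^\infty\mathcal K(t')\phi(t+t')\,dt'$, and let $\hat{\mathcal K}$ be the Laplace transform of $\mathcal K$.

**Lemma 4.2.** *Fix $\varepsilon$. For all $\gamma'>0$ outside a countable set, the following holds for small $a$. The operator $I-\hat{\mathcal K}(\gamma')$ is invertible on $C^2(K)$. The operator $I-\mathcal C$ has a right inverse for the norm*
$$\sup_{t\ge t_0}t^{-N}e^{\gamma't}\|\phi(t)\|_{C^2}.$$
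*The bounds are independent of $a$, of $N\ge0$, and of $t_0\ge t_0(N)$. On bounded sets, the right inverse is continuous for locally uniform convergence in time.*

*Proof.* Let $a=0$ and $N=0$. The operators $\mathcal K(t')$ are compact, norm continuous in $t'$, and $O(1+t')$. So $\hat{\mathcal K}$ is analytic and compact in the right half-plane, and small far to the right. By the analytic Fredholm theorem, $I-\hat{\mathcal K}$ is invertible off a discrete set. Choose $\gamma'$ so that the line $\gamma'+i\mathbb R$ avoids this set.

On this line, $(I-\hat{\mathcal K})^{-1}-I$ is the Fourier transform of an integrable kernel, by Wiener's argument. Its part at bounded frequencies is smooth with compact support. At high frequencies a Neumann series applies, because $e^{-\gamma't'}\mathcal K(t')$ minus a band-limited mollification of it is small in $L^1$.

This inverts $I-\mathcal C$ on the whole time axis. Since $\mathcal C$ uses only future values, extending data constantly to $t<t_0$ gives a right inverse on $[t_0,\infty)$.

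As $a\to0$, the weighted kernels converge in $L^1$. Conjugation by $\max(t,t_0)^N$ changes the operator by $o(1)$ as $t_0\to\infty$. Both perturbations are handled by Neumann series. Continuity follows from dominated convergence. ∎

## 5. The linear response

We perturb the travelling vortex by the field $\mu h$, where
$$\mu=e^{-\gamma t},\qquad h=\pm e^x\sin y .$$
To first order, the stream function will be $\Psi=\Psi^*+\mu\varphi$, and the edge of the bubble will be $\{\Psi=\mu\eta\}$. Erosion means that $\eta<0$ near $R$.

We have $w^{\rm lin}[\mu\varphi]=\mu w$, where
$$(U\cdot\nabla-\gamma)w=-\nabla^\perp\varphi\cdot\nabla\omega_c. \tag{5.1}$$
Put $\mathcal Sq=\int_\Lambda G(\cdot,z')q\,ds$. Let $J(\sigma)=e^{\sigma/2}$ for $\sigma\le0$, and $J(\sigma)=e^{\gamma s}$ for $\sigma\ge0$.

**Proposition 5.1.** *We can choose $\gamma$, $\varepsilon$ and the sign of $h$ so that Lemma 4.2 applies to $\gamma$ and to $(1+\beta/2)\gamma$, and so that for small $a>0$ there is a solution of (5.1) and*
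$$\varphi=h+Gw+a\mathcal Sq,\qquad q=\varphi|_\Lambda-\eta,\qquad\frac{d\eta}{ds}=-\gamma q . \tag{5.2}$$
*It satisfies $|q|+\|\varphi\|_{C^{1/2}(\mathcal T_\sigma)}+\|\eta\|_{C^{1,1/2}(\mathcal T_\sigma)}\le C'J$. For some $m>0$,*
$$\eta\sim-\gamma me^{\gamma s},\qquad q\sim-\eta\qquad(\sigma\to+\infty). \tag{5.3}$$

*Proof.* We take $\eta(s)=-\gamma\int_{-\infty}^se^{\gamma(s-s')}\varphi\,ds'$. The main point is to show that $m=\int_\Lambda e^{-\gamma s}\varphi\,ds$ is nonzero. Start with $h=e^x\sin y$.

*Step 1: the point vortex.* Its displacement $\mu\zeta$ satisfies
$$-\gamma\zeta=\nabla^\perp h(z_0)+(v_0'(d)\zeta_2,0). \tag{5.4}$$
So $\zeta_2=\gamma^{-1}\sin d$ and $\gamma\zeta_1+v_0'\zeta_2=-\cos d$. The response is
$$\varphi_0=h+\zeta\cdot\nabla_{z'}G(\cdot,z_0)=h-\zeta_1\partial_x\Psi_0+\zeta_2(\partial_d\Psi_0+v_0'y).$$
Since $dy/ds=-\partial_x\Psi_0$, integration by parts gives
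$$m_0=\int_{\Lambda_0}e^{-\gamma s}\Big(h-y\cos d+\frac{\sin d}\gamma\,\partial_d\Psi_0\Big)ds .$$
By (2.3), $\gamma m_0$ has a nonzero limit as $\gamma\to0$. Restrict $\gamma$ to an interval $[\gamma_0/2,\gamma_0]$ with $\gamma_0$ small.

*Step 2: a small core, with $a=0$.* Let $\varphi=h+Gw$ solve (5.1). We claim that $\varphi\to\varphi_0$ away from $z_0$ as $\varepsilon\to0$, uniformly in $\gamma$.

Since $\int w=0$, we can write $w=-\zeta\cdot\nabla\omega_c+\tilde w$, where $\tilde w$ has zero first moments. Differentiating $U\cdot\nabla\omega_c=0$ gives
$$(U\cdot\nabla-\gamma)\tilde w=-(\nabla^\perp\mathcal N\tilde w+\mathbf f)\cdot\nabla\omega_c,\qquad\mathbf f=\nabla^\perp(h+G^\circ w+\zeta\cdot\nabla G^\circ\omega_c)+\gamma\zeta .$$
On $K$ we have $|\mathbf f|\le C(1+|\zeta|+\|\tilde w\|_1)$. For $\hat w=\varepsilon^2\tilde w(z_0+\varepsilon\,\cdot)$, the equation becomes
$$\hat w=f'(\psi)(I-\Pi_\varepsilon)\big(\mathcal N\hat w+O(\varepsilon\sup|\mathbf f|)\big).$$
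Here $\Pi_\varepsilon$ averages along the flow of $\nabla^\perp\psi$ with weight $\varepsilon^2\gamma e^{-\varepsilon^2\gamma t'}dt'$. On continuous functions it tends to the angular average.

It follows that $\|\hat w\|_\infty\le C\varepsilon\sup|\mathbf f|$. Otherwise, normalizing $\hat w$ and using the compactness of $\mathcal N$, we get a nonzero uniform limit that solves $\hat w=f'(\bar\psi)\mathcal N\hat w$ and has no radial part and no first moments. This contradicts (ND). Hence $\|\tilde w\|_1\le C\varepsilon(1+|\zeta|)$.

The first moment of (5.1) is $-\gamma\int zw=\int(Uw+\omega_c\nabla^\perp\varphi)$. The terms containing $\mathcal N$ cancel by antisymmetry. What remains is (5.4) with an error $o(1+|\zeta|)$, which proves the claim.

By dominated convergence, the corresponding integral $m_\varepsilon$ tends to $m_0$. Fix a small $\varepsilon$, and then fix $\gamma$ so that $\gamma$ and $(1+\beta/2)\gamma$ avoid the countable set of Lemma 4.2.

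*Step 3: $a>0$.* Use the unknown $j=e^{-\gamma s}\varphi|_\Lambda$, so that $q=e^{\gamma s}(j+\gamma\int_{-\infty}^sj)$. Put
$$\|j\|=\sup|j|/\varpi,\qquad\varpi=e^{-3|\sigma|/4}+\frac aL1_{\{\sigma>0\}} .$$
Since $ds\asymp d\sigma/L$, we have $\int\varpi\,ds\le C$, uniformly in $a$. Therefore
$$e^{-\gamma s}|q|\le\big(\varpi+C\gamma\min(1,e^{3\sigma/4})\big)\|j\| .$$
By (P1), the operator $Tj=ae^{-\gamma s}\mathcal Sq|_\Lambda$ has norm at most $C(a+\gamma)$.

Solve $(I-\hat{\mathcal K}(\gamma))\varphi=h+a\mathcal Sq$ on $K$. The system becomes $j=j^0+Tj+T'j$, where $j^0$ is the response to $h$ alone and $T'$ is the feedback through the core. With constants depending on $\varepsilon$ and $\gamma$ but not on $a$, we have $\|T'\|=O(a)$ and $j^0=O(e^{-3|\sigma|/4})$. Also $\int j^0ds\to m_\varepsilon$ as $a\to0$.

Since $\int_{-\infty}^sj^0=1_{\{s>0\}}\int j^0+O(e^{-3|\sigma|/4})$, we get $\|Tj^0\|\le C\gamma|\int j^0|+O(a)$. The Neumann series gives a solution with
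$$m=\int j\,ds=m_\varepsilon(1+O(\gamma))+o(1)\ne0 .$$
Choose the sign of $h$ so that $m>0$. The estimates follow from (P1), (3.2) and (5.2). Finally, (5.3) holds because $j\to0$. ∎

## 6. The eroding bubble

Put $E=t^N\mu^{1+\beta/2}$ and $\varphi^e=h+Gw$. Call $\phi^e\in C([t_0,\infty);C^2_b(S))$ *admissible* if it vanishes on $\partial S$ and, on $\{x<x_1\}\setminus B_0$, it is harmonic, $C^1$ in time, and satisfies
$$|\phi^e-\mu\varphi^e|+|\partial_t\phi^e+\gamma\mu\varphi^e|\le\delta E. \tag{6.1}$$
By reflection, both differences have $C^1(\mathcal T_\sigma)$ norm at most $C\delta Ey$.

Consider the Euler equation with this external field:
$$D_t\theta:=\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\Psi,\qquad\Psi=\Psi^*+\phi,\qquad\phi=\phi^e+aG(\theta-\theta^*). \tag{6.2}$$
The classical theory [12, 14], with an added Lipschitz drift, gives a unique global solution that depends continuously on $\phi^e$.

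**Proposition 6.1.** *There is $\theta(t_0)\in C_c^\infty(S)$, with values in $[0,1]$, such that for every admissible $\phi^e$ and all $t\ge t_0$:*

*(i) $\theta=1$ on $2B_0$, and $\theta=0$ for $x\ge x_1$.*

*(ii) $|G(\theta-\theta^*)-\mu\mathcal Sq|\le C_AE/\gamma$ on $2B_0$.*

*(iii) $\theta(t,-b,y)=1$ for some $y\le a\,e^{-ca\gamma(t^2-t_0^2)}$, and $\|\nabla u\|_\infty\ge ca\gamma t$.*

The proof occupies this section. From now on, $o(\cdot)$ refers to $t_0\to\infty$, uniformly for $t\ge t_0$.

### 6.1 Scales

Put $\lambda=a\gamma t$ and $V(\sigma)=Ee^{\beta\sigma}$. Define $r_F$, $r_R$, $\sigma_1$, $\nu$ and $r_S$ by
$$A\lambda r_F^{2-\beta}=E=A\lambda r_R^{2+\beta},\qquad V(\sigma_1)=\mu,\qquad\nu=-\mu\eta(\sigma_1)=A^4\lambda r_S^2 .$$
Here $V$ is the error allowed in the linear approximation. It imposes no restriction below the scales $r_F$ and $r_R$. The edge of the bubble will miss $R$ by the flux $\nu$, which corresponds to a distance of order $r_S$. Put
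$$\sigma_F=\log r_F,\qquad\sigma_R=-\log r_R,\qquad\sigma_S=-\log(A^3r_S),\qquad\kappa(\sigma)=e^{\sigma_F-\sigma}+e^{\sigma-\sigma_S}.$$

For $\sigma>0$ we have $s\asymp a^{-1}\log(1+a\sigma)$. So $\nu/\mu\to\infty$, and $J\le t^{n_0}$ for $\sigma\le\gamma t$, where $n_0$ depends only on $a$ and $\gamma$. Take $N=10(n_0+1)$. The definitions give
$$r_F=\mu^{21/38+o(1)},\qquad t^{-1}\le\frac{r_S}{\sqrt\mu}\le t^{n_0},\qquad\frac{r_R}{\sqrt\mu}\ge t^{4n_0+3},\qquad\frac{e^{-\sigma_1}}{\sqrt\mu}=t^{10N}.$$
In particular $\sigma_1<\sigma_R<\sigma_S\le\sigma_1+C'\log t$. We have $L\asymp\lambda$ at these three points and at $\sigma_F$. The logarithmic time derivatives of $E$, $r_F$, $r_S$ and $\nu$ are $O(\gamma)$. Substitution also gives
$$\begin{aligned}
\mu J\kappa^{1/4}&=o(V)&&\text{on }[\sigma_F,\sigma_S],\\
\mu J&=o(V)&&\text{outside }[\sigma_F+C',\sigma_R-C'],\\
\mu J&=o(Ly^2)&&\text{on }[\sigma_F,\sigma_R].
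\end{aligned} \tag{6.3}$$

### 6.2 The bootstrap hypotheses

Let $\Gamma(t)$ be the closure of $\{0<\theta<1\}$. This compact set moves with the fluid, and $\theta$ is locally constant off it.

Let $g(r)=0$ for $r\le1$, $g(r)=(r-1)^2$ on $[1,2]$, and $g(r)=(2/r)^{1/2}$ for $r\ge2$. Define the barrier $H=\max(H_1,H_2)$ by
$$H_1=r_F\Big(\frac{r_F}{b-x}\Big)^p,\qquad H_2=A^4r_S\,g\Big(\frac{\min(-\xi,r_0)}{r_S}\Big)e^{-\xi/10}.$$
Let $\mathcal T^\sharp=\mathcal T\cap\{\sigma_F\le\sigma\le\sigma_S\}$. We use three regions.

- The layer along the axis, including the wake, is $\mathcal W=\{x\le b-r_F,\ y\le H\}$.
- The front box is $\mathcal F=\{|x-b|\le r_F,\ y\le r_F\}$.
- The arc $\mathcal A$ consists of the points of $\mathcal T^\sharp$ with $|\tau|\le1$ which, if $\sigma>\sigma_1$, also satisfy
$$\Big|\frac\Psi\nu+1\Big|\le\frac14+\frac{\sigma-\sigma_1}{\sqrt t}. \tag{6.4}$$

The right side of (6.4) is at most $\frac12$. With $\rho=\Psi-\mu\eta$, the hypotheses are:

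**(H1)** $\Gamma\subset\mathcal W\cup\mathcal F\cup\mathcal A$, and $\theta=1$ on $B_0$.

**(H2)** For $z,z'\in\Gamma\cap\operatorname{int}\mathcal T$ with $\mathsf d=\mathsf d(z,z')<1$, and with $V=V(\sigma(z))$,
$$|\rho(z)|\le V/4,\qquad|\rho(z)-\rho(z')|\le V\mathsf d^\alpha .$$

These conditions are closed in time. They do not require $\Gamma$ to be a graph. In Sections 6.3–6.7 we assume them at one time and show that every possible equality moves strictly in the allowed direction. By compactness of $\Gamma$, they then persist for a short time.

### 6.3 The size of the perturbation

Let $Q_F(r)=\{|x-b|\le4r,\ y\le r\}$, and define $Q_R(r)$ in the same way around $R$. Put
$$W=\nu\min(1,e^{\sigma/2})+E\min(1,e^{\beta\sigma}),$$
$$\mathcal D=\mathcal W\cup Q_F(r_F)\cup Q_R(2A^4r_S)\cup\{z\in\mathcal T^\sharp:|\Psi^*|\le4W\}.$$

**Lemma 6.2.** *We have $\theta=\theta^*$ off $\mathcal D$, and $|\phi|\le(C_Aa+o(1))W$ on $\mathcal T^\sharp$. Moreover,*
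$$|\nabla\phi|\le C_Aar_F\ \text{ on }B(F,4r_0),\qquad|\nabla\phi|\le C_Aar_S\ \text{ on }\{|x|\le x_1-1\}\setminus2B_0. \tag{6.5}$$

*Proof.* Let $M=\max_{\mathcal T^\sharp}|\phi|/W$. By (H2), (5.3) and (6.4), $|\Psi|\le3W$ on $\Gamma\cap\mathcal A$. So $\Gamma$ lies in the set $\mathcal D_M$ obtained by replacing $4W$ with $(3+M)W$. Since $\Psi^*$ increases with $\tau$, each point outside $\mathcal D_M$ can be joined outside $\mathcal D_M$ either to $B_0$ or to $x=+\infty$. Hence $\theta=\theta^*$ there.

The part of $\mathcal D_M$ along the arc has area at most $C(1+M)W$ per unit $\sigma$. By (P1), its potential is at most $C(1+M)W$.

Let $r_*$ mean $r_F$ at $F$ and $r_S$ at $R$. At distance $r'\le r_0$ from a corner we have $H\le C_Ar_*(r_*/r')^{1/2}$. Elsewhere $H\le C_Ar_S^{3/2}e^{|x|/10}$. Let $\mathcal W'$ be $\mathcal W$ with the two boxes removed. Near a corner, $|z-z'|\ge c(y+r')$ for $z\in\mathcal T^\sharp$ and $z'\in\mathcal W'$. Integration gives
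$$\int_{\mathcal W'}\frac{y\,H(x')}{|z-z'|^2}\,\mathsf e\,dz'\le C_A\mathcal M,\qquad\mathcal M:=r_F^2e^{-(\sigma-\sigma_F)/2}+r_S^2e^{-(\sigma_S-\sigma)/2}. \tag{6.6}$$
By (2.2), the potentials of $\mathcal W'$ and of the boxes are at most $C_A\mathcal M\le C_AW$. Also $|\phi^e|\le C'\mu y=o(W)$. Thus $M\le C_Aa(1+M)+o(1)$, which proves the first two claims.

At distance $r'$ from a corner, the part of $\mathcal D$ along the arc has Euclidean thickness at most
$$CW/(Lr')\le C_Ar_*(r_*/r')^{1/2}.$$
A strip of length $r'$ and thickness $l$ contributes at most $Cl(1+\log^+(r'/l))$ to $\int|z-z'|^{-1}dz'$. Summing over dyadic $r'$ gives $C_Ar_*$. Near $F$, all remaining parts of $\mathcal D$ contribute at most $\mu^{3/4+o(1)}=o(r_F)$. Since $r_F\le r_S$, this proves (6.5). ∎

We record three consequences.

First, $|\nabla\phi|\le C_Aa\kappa y$ on $\mathcal T^\sharp$, and $\mathcal D\cap\mathcal T^\sharp$ lies within $C_A\kappa$ of $\Lambda$ in $\tau$. So (3.2) holds for $\Psi$ and $u$ on $\mathcal T^\sharp$. By (6.3), it also holds for $\rho$ on $[\sigma_F,\sigma_R]$.

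Second, let $\tilde\theta$ equal $1$ on $B_0$, $0$ for $x\ge x_1-1$, and $1_{\{\Psi>0\}}$ elsewhere. Then $\tilde\theta=\theta^*$ off $\mathcal D$. This follows from Proposition 3.1(c), Lemma 6.2 and the global bound $|G(\theta-\theta^*)|\le Cy$. Since $\tilde\theta u=\nabla^\perp(\tilde\theta\Psi)$, we obtain
$$\partial_tG\theta(z)=\int_{\mathcal D}(\theta-\tilde\theta)\,u\cdot\nabla_{z'}G(z,z')\,dz'. \tag{6.7}$$

Third, on $\mathcal W'$ we have $|u_1|\le C\lambda\min(1,r')$. The log-Lipschitz bound gives $|u_2|\le C\lambda H$ there, since $a\log(1/H)\le C\lambda$. By (2.2) and (6.6),
$$\int_{\mathcal W'}|u\cdot\nabla_{z'}G|\,dz'\le C_A\lambda\mathcal M\qquad(z\in\mathcal T^\sharp). \tag{6.8}$$

### 6.4 Flatness of the transition set

Define $\ell(\sigma)$ by $\ell^{1-\alpha}=V/(Ly^2)$. Then $\ell\le C_A$ on $[\sigma_F,\sigma_R]$. It is as small as we wish at distance $C_A$ from the endpoints.

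Where $\ell$ is small, consider a column $I\times[-2,2]$, where $I$ has length $l\in[\ell,1]$. For two points of $\Gamma$ in it, (3.2) for $\rho$ and (H2) give $\mathsf d\le Cl+C\ell^{1-\alpha}\mathsf d^\alpha$. Hence $\mathsf d\le Cl$.

Let $\rho_0$ be the value of $\rho$ at any point of $\Gamma$ in the column. Since $\rho$ increases with $\tau$,
$$\theta=1_{\{\rho>\rho_0\}}\quad\text{in the column, outside the band }\{|\rho-\rho_0|\le CVl^\alpha\}. \tag{6.9}$$
The band has diameter at most $Cl$ and thickness at most $C\ell^{1-\alpha}l^\alpha$. Also $\nabla^\perp\rho\cdot\nabla1_{\{\rho>\rho_0\}}=0$. So for $k$ supported in the column, integration by parts gives
$$\Big|\int k\,\nabla^\perp\rho\cdot\nabla\theta\,dz\Big|\le CLy^2\int_{\rm band}|\partial k|\,d\sigma d\tau\le CVl^{1+\alpha}\sup|\partial k|. \tag{6.10}$$

We also claim that for $z\in\Gamma\cap\mathcal A$ with $\sigma_F+1\le\sigma\le\sigma_R-1$, and for $c\ell\le\mathsf d(z,z')\le1$,
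$$|u(z)-u(z')|\le(CL+C_Aa)|z-z'|, \tag{6.11}$$
with $C$ independent of $\alpha$. Since $|u|\le CLy$, only small $\mathsf d$ matters.

In the disc $B(z,cy)$, write $\Psi$ as a harmonic function plus $a\mathcal N(\theta1_{B(z,cy)})$. The harmonic part has Hessian $O(L)$ in the half-size disc. The difference quotient of the gradient of the other part is at most $Ca$ plus
$$a\,\Big|\int_{2|z-z'|<|z''-z|<cy}\nabla^2\mathcal N(z,z'')\,\theta\,dz''\Big| .$$
The kernel $\nabla^2\mathcal N$ integrates to zero over half-annuli. By (6.9) and the $C^{1,1/2}$ bound on $\rho$, $\theta$ differs from the indicator of a half-plane through $z$ on a proportion at most $C((\ell/l)^{1-\alpha}+l^{1/2})$ of $B(z,ly)$. Summing over dyadic $l\ge c\ell$ proves (6.11). Where $\ell$ is not small, there are at most $C_A$ such scales and no cancellation is needed.

### 6.5 The time derivative of the stream function

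**Lemma 6.3.** *Let $P=\partial_tG\theta+\gamma\mu\mathcal Sq$. On $\mathcal T\cap\{\sigma_F\le\sigma\le\sigma_R\}$, and for $\mathsf d\le1$,*
$$|P(z)|\le C_AV,\qquad|P(z)-P(z')|\le C_AV(\mathsf d+\ell)^\alpha. \tag{6.12}$$
*On $2B_0$, $|P|\le C_AE$. On $\mathcal T\cap\{\sigma_1\le\sigma\le\sigma_S\}$,*
$$|\partial_t\Psi|\le C'\nu\log t. \tag{6.13}$$

*Proof.* Let $\chi(\sigma)$ be a cutoff that equals $1$ on $[\sigma_F+C_A,\sigma_R-C_A]$ and is supported where $\ell$ is small. Put $\chi=0$ on $\mathcal D\setminus\mathcal T$. Split the kernel in (6.7) as $(1-\chi)G+\chi G$.

The first part is an integral over $\mathcal W'$, $Q_F(C_Ar_F)$ and $Q_R(C_Ar_R)$. In these boxes $|u|$ is at most $C_A\lambda r_F$ and $C_A\lambda r_R$, respectively. On $\mathcal W'$ we use (6.8) and harmonicity in $z$. So the $C^{1/2}(\mathcal T_\sigma)$ norm of this part is at most
$$C_A\lambda\big(r_F^2e^{-(\sigma-\sigma_F)/2}+r_R^2e^{-(\sigma_R-\sigma)/2}\big)\le C_AV .$$

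The second part equals $-\int\chi G\,u\cdot\nabla\theta$. Write $u=\nabla^\perp\rho+\mu\nabla^\perp\eta$. By (5.2), the measure $\nabla^\perp\eta\cdot\nabla\theta^*\,dz$ is $\gamma q\,ds$ on $\Lambda$. So the second part is
$$-\gamma\mu\,\mathcal S(\chi q)+\mu\int(\theta-\theta^*)\nabla^\perp\eta\cdot\nabla(\chi G)-\int\chi G\,\nabla^\perp\rho\cdot\nabla\theta .$$
By (P1) and (6.3), the first term differs from $-\gamma\mu\mathcal Sq$ by $o(V)$ in $C^{1/2}(\mathcal T_\sigma)$. By (P2) and (6.3), the second term is $o(V)$ in the same norm.

For the increment of the third term, put $k=\chi\,(G(z,\cdot)-G(z',\cdot))$. Decompose $k$ by a Whitney partition of unity in the variable $\sigma''$, relative to the two points $\sigma(z)$ and $\sigma(z')$. Use interval lengths $l$ between $\ell$ and $1$. By (2.4) and (6.10), the pieces contribute as follows.

- A piece of length $l\le\mathsf d$, away from the two points, contributes at most $CVl^\alpha(1+\log(\mathsf d/l))$.
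- A piece of length $\mathsf d\le l<1$, away from the two points, contributes at most $CV\mathsf d\,l^{\alpha-1}$.
- A unit piece at $\sigma''$ contributes at most $C\mathsf d\,V(\sigma'')e^{-|\sigma-\sigma''|}$.
- For the boundedly many pieces of length $\ell$ next to the two points, use the first inequality in (6.10). Each contributes at most $CLy^2\ell(1+\log^+(\mathsf d/\ell))$, and $Ly^2\ell=V\ell^\alpha$.

The sum is at most $C_AV(\mathsf d+\ell)^\alpha$. The same decomposition of $\chi G(z,\cdot)$ gives the bound on $|P|$. For $z\in2B_0$ the kernel is smooth on $\mathcal D$, and all these estimates apply with $\sigma=0$.

For (6.13), estimate (6.7) in absolute value. The arc contributes at most $C\nu(1+\log^+(Ly^2/\nu))\le C'\nu\log t$. The boxes in $\mathcal D$ and the set $\mathcal W'$ contribute at most $C_A\lambda\mathcal M\le C_A\nu$. Finally, $|\partial_t\phi^e|\le C'\mu$. ∎

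### 6.6 Persistence of (H2)

For $\sigma\le\sigma_F+2$, (3.1), (6.3) and (6.5) give
$$|\rho|+|\partial\rho|\le C\lambda r_Fy+o(V)\le(C/A+o(1))V .$$
The same holds for $\sigma\ge\sigma_R-2$, with $r_R$ in place of $r_F$. So (H2) is strict in these zones, which are the only ones where $\Gamma$ can enter $\mathcal T$. At $\mathsf d=1$, its second inequality follows strictly from the first. It is also strict for $0<\mathsf d\le c\ell$, since $|\partial\rho|\le CLy^2$.

In the remaining cases, use $D_t\Psi=\partial_t\Psi$ to write
$$D_t\rho=aP+(\partial_t\phi^e+\gamma\mu\varphi^e)+\mu\mathcal E,\qquad\mathcal E=\gamma(\eta-\varphi)-u\cdot\nabla\eta .$$
We have $\|\mathcal E\|_{C^{1/2}}\le C'LJ$. With $U$ in place of $u$, $\mathcal E$ vanishes on $\Lambda$ by (5.2). Hence $|\mathcal E|\le C'LJ\kappa^{1/2}$ on $\Gamma$. So its increments on $\Gamma$ are at most $C'LJ\kappa^{1/4}\mathsf d^{1/4}$. By (6.1), (6.3) and (6.12),
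$$\frac{|D_t\rho(z)|}V+\frac{|D_t\rho(z)-D_t\rho(z')|}{V\mathsf d^\alpha}\le(C_Aa+C\delta+o(1))L .$$

On the other hand, $D_t\sigma\ge cL$ and (6.11) give, along the two trajectories,
$$\frac d{dt}\log V\ge c\beta L-C\gamma,\qquad\frac d{dt}\log(V\mathsf d^\alpha)\ge c\beta L-C\gamma-C\alpha L .$$
For small $\alpha$, $\delta$, $\gamma$ and $a$, the right sides of (H2) therefore grow strictly faster than the left sides at any equality.

### 6.7 Persistence of (H1)

*The velocity on the barrier.* We claim that at a point of $\{y=H\}$ with $|\xi|\le r_0$,
$$|u_1-\Omega\xi|\le\tfrac1{10}\Omega\max(|\xi|,r_S/2),\qquad|u_2+\Omega y|\le\tfrac1{10}\Omega y, \tag{6.14}$$
where $\Omega=\Omega(2|z-R|+r_S)$. Likewise, for $r_F\le b-x\le r_0$, the ratios $u_1/(b-x)$ and $u_2/y$ lie in $[0.9\,\Omega,1.1\,\Omega]$, where $\Omega=\Omega(2|z-F|)$.

Let $r$ be the distance to the corner. The bounds on $u_1$ follow from (3.1) and (6.5). So do those on $u_2$ when $r\le C_Ar_*$ and $y\ge r_*/C_A$. Otherwise apply Lemma 2.1 to $\Psi$ minus the quadratic in (3.1). There are two cases.

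- If $r\ge C_Ar_*$, use the radius $r/10$. In that half-disc $H$ varies by a bounded factor, and $\theta$ is constant above the barrier.
- The remaining points are near $R$ and have $\xi\ge-\frac54r_S$. Use the radius $r_S/4$. In that half-disc $H(x')\le C_A(y+|x'-x|^2/r_S)$. Also $\theta=1$ above the barrier, because one can move up to height $r_S$ and then to the right, into the bubble, without meeting $\Gamma$.

Away from the corners, apply Lemma 2.1 to $\Psi-\Psi_0$, or use the gradient bound directly if $y$ is not small. This shows that $u_1$ and $u_2/y$ on the barrier are as close as we wish to their values for the point vortex.

*The barrier is not crossed.* Where $y=H=H_1$,
$$D_t\log\frac y{H_1}=\frac{u_2}y-\frac{p\,u_1}{b-x}+O(p\gamma).$$
Near $R$ this is negative because of the first term. On the rest of the barrier it is negative because of the second term, once $p$ is large.

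Where $y=H=H_2$, the quantity $D_t\log(y/H_2)$ is at most
$$\begin{cases}-0.9\,\Omega+O(\gamma),&r_S\le-\xi\le2r_S,\\-0.9\,\Omega+0.55\,\Omega+O(\gamma),&2r_S\le-\xi\le r_0,\\u_2/y+u_1/10+O(\gamma),&-\xi\ge r_0.\end{cases}$$
In the first case we used that $-\xi/r_S$ increases. In the last case, the point-vortex flow has $u_2\le0$ and $u_1\le-c$ on the barrier. So all three bounds are negative.

*The front box.* A particle can thus leave $\mathcal W$ only into $\mathcal F$. By (3.1) and (6.5), the flow points strictly inward on the moving vertical sides of $\mathcal F$. It also points strictly inward on the sides $\tau=\pm1$ of $\mathcal A$ near $F$. The top of $\mathcal F$ leads into $\mathcal A$.

*The arc.* The rest of the sides $\tau=\pm1$ does not meet $\Gamma\cap\mathcal A$. Indeed, there $|\Psi^*|\ge cLy^2\ge cA^2\nu>4W$.

At $\sigma=\sigma_1$, (H2) gives $|\Psi+\nu|\le\mu/4=o(\nu)$ on $\Gamma$, so (6.4) is strict there. For $\sigma>\sigma_1$, (6.13) gives $|D_t(\Psi/\nu)|\le C'\log t$. The right side of (6.4) grows along trajectories at rate at least $c\lambda/\sqrt t$, which is much larger. So (6.4) persists.

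Finally, at $\sigma=\sigma_S$ we have $y=A^3r_S$ and $-\Psi\asymp A^4\lambda r_S^2$. Also $\Psi=\Omega\xi y+O(C_Aar_S^2)$ with $\Omega\asymp\lambda$. Hence $-\xi\asymp Ar_S$, and so $H_2\asymp A^{7/2}r_S>y$. The end of $\mathcal A$ therefore lies in the interior of $\mathcal W$. This is where the sign $m>0$ is essential. So (H1) persists.

### 6.8 The initial datum

At $t=t_0$, let $\Lambda'$ be the graph $\{\Psi^*=-\mu q(\sigma)\}$ over $[\sigma_F,\sigma_S]$. On it $\mu|q|\le3W$ and $|\tau|<1$. On $[\sigma_1,\sigma_S]$ the parameter $s$ varies by $o(1)$, so $\mu q=(1+o(1))\nu$ there by (5.3). As above, the rear endpoint of $\Lambda'$ is interior to $\mathcal W$.

Close $\Lambda'$ to a Jordan curve through the interior of $\mathcal W\cup\mathcal F$. Let $\theta^0$ be the indicator of the enclosed region. The proof of Lemma 6.2 applies to $\theta^0$, and shows that (6.4) holds strictly on $\Lambda'$. On $\Lambda'$ we have
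$$\rho=(\phi^e-\mu\varphi^e)+a\big[G(\theta^0-\theta^*)-\mu\mathcal Sq\big]+\mu\big[\varphi-\varphi|_\Lambda(\sigma)\big].$$

Since $dz=d\sigma\,d\Psi^*/(U\cdot\nabla\sigma)$, the part of $\theta^0-\theta^*$ along the arc is an average of measures $\mu q\,d\sigma/(U\cdot\nabla\sigma)$. They are carried by graphs within $C_A\kappa$ of $\Lambda$. By (P1) and interpolation, each unit piece contributes $O(\mu J\kappa^{1/4})$ to the first bracket in $C^{1/4}$, with decay $e^{-|\sigma-\sigma'|}$. The boxes and $\mathcal W'$ contribute at most $C_A\mathcal M=o(V)$. The ends of $\Lambda$ contribute $o(V)$ by (6.3).

The second bracket is $O(J)$ in $C^{1/2}$ and $O(J\kappa^{1/2})$ on $\Lambda'$. By (6.3), the local $C^{1/4}$ norm of $\rho$ on $\Lambda'$ is therefore at most $(C\delta+o(1))V$.

So the Jordan curve satisfies (H1) and (H2) with room to spare. Let $\theta(t_0)$ be a sufficiently fine mollification of $\theta^0$. This changes $\Psi$ arbitrarily little in $C^1$, and (H2) is automatic for very close pairs. Hence (H1) and (H2) hold at $t_0$ for every admissible $\phi^e$. They then hold for all $t\ge t_0$.

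### 6.9 Proof of Proposition 6.1

Part (i) follows from Lemma 6.2. The function in (ii) tends to zero on $2B_0$, and its time derivative is $P$. Integrating Lemma 6.3 from $t$ to $\infty$ gives (ii).

For (iii), consider the rectangle $\{|\xi|\le r_S,\ y\le r_S\}$. There $\Gamma\subset\{y\le H_1\}$, and $\theta=1$ above $\Gamma$, as shown in Section 6.7. We claim that in this rectangle $\Gamma$ also stays below
$$H_3=h_*(t)+\frac{(|\xi|-r_S/2)_+^2}{r_S},\qquad\dot h_*=-c_1\lambda h_*,\qquad h_*(t_0)=2\max_{|\xi|\le r_S}H_1(t_0).$$

Since $H_1=o(r_S)$, a first contact must have $|\xi|\le\frac34r_S$. At such a point, Lemma 2.1 with radius $r_S/4$ gives (6.14), with $\Omega\asymp\lambda$. So $D_ty\le-c\lambda y$. By (6.14), $|\xi|/r_S$ increases where the quadratic term in $H_3$ is nonzero. So $D_tH_3\ge-c_1\lambda H_3$. For $c_1<c$, contact is impossible, which proves the claim.

Thus $\theta(t,-b,2h_*(t))=1$, where
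$$h_*(t)=h_*(t_0)\,e^{-c_1a\gamma(t^2-t_0^2)/2},\qquad 2h_*(t_0)\le a .$$
Finally, by (3.1) and (6.5), $u_1$ increases by at least $c\lambda r_S$ between the points $\xi=-r_S$ and $\xi=r_S$ of the axis. Hence $\|\nabla u\|_\infty\ge c\lambda$. ∎

## 7. Proof of the theorem

It remains to generate an admissible $\phi^e$ by freely moving vorticity.

**The second vortex.** Take the core of Proposition 3.1 with $a=0$, and multiply it by the constant that makes its speed $v+\gamma$. If $h=-e^x\sin y$, also apply the symmetry $\omega(x,y)\mapsto-\omega(x,\pi-y)$, which preserves the speed. Call the result $\omega_c'$.

In our frame it is centred at $x=\gamma t+\text{const}$. By (2.1), we can choose the constant so that its stream function is $\mu h+O(\mu^2)$ on $\{x<x_1\}$.

Lemmas 4.1 and 4.2 apply to $\omega_c'$ in its own frame, on the corresponding disc $K'$ and with an operator $\mathcal C'$. Choose an exponent $\gamma_2\in(0.8\gamma,0.9\gamma)$ that Lemma 4.2 allows for it.

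**The fixed point.** Consider continuous functions $e_1(t)\in C^2(K)$ and $e_2(t)\in C^2(K')$ with
$$\|e_1(t)\|_{C^2}\le\delta_1E,\qquad\|e_2(t)\|_{C^2}\le e^{-\gamma_2t}. \tag{7.1}$$
They form a closed convex set for locally uniform convergence in time. Using the right inverses of Lemma 4.2, put
$$\phi_1=\mu\varphi+(I-\mathcal C)^{-1}e_1,\qquad\phi_2=(I-\mathcal C')^{-1}e_2 .$$
Lemma 4.1 gives cores $\omega_1=\omega_c+w_1$ and $\omega_2=\omega_c'+w_2$. Set $\phi^e=Gw_1+G\omega_2$.

We check that $\phi^e$ is admissible. We have $|w_1-\mu w|\le(C_1\delta_1+o(1))E$, where $C_1$ depends on $\varepsilon$ and $\gamma$ but not on $a$. Moreover,
$$\partial_tGw_1=\int\nabla_{z'}G\cdot\big(Uw_1+\omega_c\nabla^\perp\phi_1+w_1\nabla^\perp\phi_1\big)\,dz' .$$
By (5.1), this equals $-\gamma\mu Gw$ up to an error of the same form. On $\{x<x_1\}$, the function $G\omega_2-\mu h$ and its time derivative are $O(\mu^{1.8})=o(E)$. So (6.1) holds if $\delta_1$ is small, independently of $a$.

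Let $\theta$ be the solution from Proposition 6.1. Define, on $K$ and $K'$ respectively,
$$\begin{aligned}
\tilde e_1&=(Gw_1-\mathcal C\phi_1)+a\big(G(\theta-\theta^*)-\mu\mathcal Sq\big)+(G\omega_2-\mu h),\\
\tilde e_2&=(Gw_2-\mathcal C'\phi_2)+G(\omega_1+a\theta).
\end{aligned}$$
Lemma 4.1, Proposition 6.1(i)–(ii) and interior estimates give
$$\|\tilde e_1\|_{C^{2,1/4}}\le(C_Aa/\gamma+o(1))E,\qquad\|\tilde e_2\|_{C^{2,1/4}}\le C'(e^{-7\gamma_2t/4}+\mu).$$
For small $a$ and large $t_0$, the map $e\mapsto\tilde e$ therefore preserves (7.1).

This map is continuous, by continuous dependence on finite time intervals and the uniform exponential tails in Section 4. The transport equations show that its image is equicontinuous in time with values in $C^0$. By interpolation, it is also equicontinuous with values in $C^2$. So the image is relatively compact, and the Schauder–Tychonoff theorem gives a fixed point.

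**The solution.** Recall that $\mathcal C(\mu\varphi)=\mu Gw$. By (5.2), the fixed point satisfies
$$\phi_1=Gw_1+G\omega_2+aG(\theta-\theta^*)\ \text{ on }K,\qquad\phi_2=Gw_2+G(\omega_1+a\theta)\ \text{ on }K'.$$
So $\omega_1$, $\omega_2$ and $\theta$ are all transported by $\nabla^\perp(G\omega-vy)$, where
$$\omega=\omega_1+\omega_2+a\theta .$$
Hence $\omega$ solves the unforced Euler equation in the frame moving with speed $v$.

Each $\phi_i$ is $Gw_i$ plus an exponentially small function that is harmonic near its disc. So exponential decay of $w_i$ in $C^{k,1/2}$ gives exponential decay of $\phi_i$ in $C^{k+2,1/2}$. By Lemma 4.1, $w_i$ then decays exponentially in $C^{k+1,1/2}$. By induction, both cores are smooth.

Thus $\omega(t_0)\in C_c^\infty(S)$. Its odd extension is smooth and compactly supported on the cylinder. Its velocity decays exponentially with all derivatives, by (2.1). By uniqueness [14], $\omega$ is the smooth solution with this datum.

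Near $R$ we have $\omega=a\theta$, and $\omega=0$ on the axis. Proposition 6.1(iii) now gives the theorem, after moving the origin of time to $t_0$. ∎
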